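# Nonparametric empirical Bayes estimates smooth features of the prior efficiently

Claude

*Autonomous unpublished manuscript*

**Abstract.** Researchers who fit the nonparametric maximum likelihood estimator (NPMLE) to noisy Gaussian measurements often report moments and other features of the estimated prior. To our knowledge, the limit distribution of these estimates has been an open problem. We show that they are $\sqrt n$-consistent, asymptotically Normal and semiparametrically efficient, in any dimension and without constraining the NPMLE. With homoskedastic noise, they are asymptotically equivalent to the classical measurement error correction. With heteroskedastic noise and a compactly supported prior, they attain the efficiency bound, which can lie strictly below the variance of that correction. The proofs rest on a quantitative form of the completeness of the Gaussian family.

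## 1. Introduction

The NPMLE of Kiefer and Wolfowitz (1956) is a standard tool for learning the distribution of a latent attribute from noisy measurements. It needs no tuning parameter and is computed by convex optimization (Koenker and Mizera, 2014). It has been applied to income dynamics (Gu and Koenker, 2017) and teacher value-added (Gilraine et al., 2020). Once the prior is estimated, it is natural to report its variance, its skewness, or the slope of one latent attribute on another.

It is not obvious that these numbers behave like ordinary estimates. The NPMLE is discrete and lies on the boundary of the parameter space, so its first-order conditions are inequalities. Chen, Gu and Kwon (2025) show that completeness of the Gaussian family can leave only one regular estimator of such a quantity, up to asymptotic equivalence: the classical measurement error correction. Their argument does not say whether any given empirical Bayes procedure is regular. For Poisson mixtures, Lambert and Tierney (1984) proved asymptotic Normality of the probabilities fitted by the NPMLE. We know of no counterpart for Gaussian mixtures, apart from the homoskedastic mean, which the NPMLE reproduces exactly.

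This paper supplies one. First, we show that with homoskedastic noise, smooth functionals of the NPMLE equal their classical unbiased estimators up to $o_P(n^{-1/2})$. All moments are covered. The prior needs only stretched-exponential tails and a nonzero absolutely continuous part. The conclusion is false for finitely supported priors.

Second, we treat heteroskedastic noise that is independent of the latent attribute. This model is overidentified, and its efficient influence function generally has no closed form. We show that the NPMLE nevertheless attains the efficiency bound when the prior has compact support.

Both results come from making the completeness argument of Chen, Gu and Kwon quantitative. Completeness says that a function whose Gaussian smoothing vanishes on the support of the prior must be zero. We use polynomial approximation to show that if the smoothing is merely small, then the function is nearly orthogonal to every smooth function. An exact identity turns this into a bound on the error of the NPMLE.

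The closest work concerns other kernels. Lambert and Tierney (1984) and Böhning and Patilea (2005) treat mixtures of count distributions, and we follow them in using the gradient inequality as an approximate likelihood equation. Tierney and Lambert (1984) study efficiency under completeness. Efficiency of nonparametric likelihood estimators is also known for interval censoring (Geskus and Groeneboom, 1999), for the structural parameter of certain semiparametric mixtures (van der Vaart, 1996), and for densities in Sobolev balls (Nickl, 2007). We borrow a convexity device from van de Geer (1996) and a moment-matching entropy bound from Ghosal and van der Vaart (2001).

For Gaussian mixtures, the literature has concentrated on Hellinger rates (Zhang, 2009; Saha and Guntuboyina, 2020; Soloff et al., 2025), recently sharpened by Chen and Wu (2026) and Hundrieser and Manole (2026). These rates carry logarithmic factors that are unavoidable in the worst case, so they yield neither $\sqrt n$-consistency nor a limit law for functionals. Zhang and Volgushev (2026) obtain parametric rates for finitely supported priors on a bounded parameter set, a case complementary to ours. Ignatiadis and Wager (2022) construct confidence intervals by methods that do not need the distribution of the NPMLE.

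Section 2 introduces the model, the homoskedastic result and the main tools. Section 3 treats heteroskedastic noise. The longer proofs are in the appendices.

## 2. Functionals of the estimated prior

We observe i.i.d. pairs $(X_i,\Sigma_i)_{i=1}^n$ with $X_i\mid\mu_i,\Sigma_i\sim N(\mu_i,\Sigma_i)$ in $\mathbb R^d$. For instance, $\mu_i$ may collect a teacher's effects on $d$ outcomes, $X_i$ their estimates, and $\Sigma_i$ the sampling covariance.

**Assumption 2.1.**

1. $\mu_i\sim G_0$ is independent of $\Sigma_i\sim Q$, and the eigenvalues of $\Sigma_i$ lie in a fixed compact subset of $(0,\infty)$.
2. $\int\exp(c|\mu|^\kappa)\,dG_0<\infty$ for some $c>0$ and $\kappa\in(0,2]$.
3. $G_0$ has a nonzero absolutely continuous part.

Part (1) is automatic when $\Sigma_i$ is constant. Otherwise it is the precision independence that the heteroskedastic NPMLE presumes, and it can fail in applications (Chen, 2025). Part (3) permits atoms, as in spike-and-slab priors.

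Let $\varphi_\Sigma$ be the $N(0,\Sigma)$ density, and let $f_G(x,\Sigma)=\int\varphi_\Sigma(x-\mu)\,dG(\mu)$. This is a density with respect to $\lambda=\text{Lebesgue}\otimes Q$. The NPMLE $\hat G$ is any measurable maximizer of $\sum_i\log f_G(X_i,\Sigma_i)$ over all distributions on $\mathbb R^d$. A maximizer exists (Lindsay, 1983; Soloff et al., 2025).

Write $f_0=f_{G_0}$ and $\hat f=f_{\hat G}$, and let $P$ and $\hat P$ be the corresponding laws. Let $P_n$ be the empirical measure. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(P)$. The score operator and its adjoint are
$$
Ah=E[h(\mu)\mid X,\Sigma],\qquad A^*u(z)=\int u(x,\Sigma)\,\varphi_\Sigma(x-z)\,d\lambda ,
$$
so that $\langle Ah,u\rangle=\int h\,A^*u\,dG_0$. The target is $\tau(G_0)$, where $\tau(G)=\int g\,dG$ for a known function $g$.

A regular estimator of $\tau(G_0)$ can exist only if $g=A^*\psi$, $G_0$-almost everywhere, for some $\psi\in L^2(P)$ (van der Vaart, 1991). We add smoothness and growth conditions on $\psi$.

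**Definition 2.2.** The function $g$ is *estimable of order* $s\in\mathbb N\cup\{\infty\}$ if $g=A^*\psi$ on $\mathbb R^d$ for a measurable $\psi(x,\Sigma)$ that is $s$ times continuously differentiable in $x$. We require that $\psi$ and each of these derivatives be bounded by a polynomial in $|x|$, uniformly in $\Sigma$.

The following functions are estimable of order $\infty$.

- Any polynomial $g$, with $\psi(x,\Sigma)=E\,g(x+iZ)$ for $Z\sim N(0,\Sigma)$.
- The functions $\cos(t'\mu)$ and $\sin(t'\mu)$.
- Any $g=b*\varphi_\Gamma$ with $b$ bounded and $\Gamma-\Sigma$ uniformly positive definite, with $\psi=b*\varphi_{\Gamma-\Sigma}$.

The sample mean $P_n\psi$ is the classical corrected estimator of $\tau(G_0)$.

### 2.1. When does the NPMLE agree with the classical correction?

**Theorem 2.3.** *Suppose Assumption 2.1 holds and $\Sigma_i$ is constant. If $g$ is estimable of order $s>2(d+1)/\kappa$, then*
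$$
\tau(\hat G)=P_n\psi+o_P(n^{-1/2}).
$$
*Hence $\sqrt n\,(\tau(\hat G)-\tau(G_0))\to N(0,\operatorname{var}_P\psi)$ in distribution, and $\tau(\hat G)$ is semiparametrically efficient.*

The expansion holds jointly for finitely many functionals, so the delta method applies. For example, take $d=2$. The slope of $\mu_1$ on $\mu_2$ computed from $\hat G$ equals
$$
\frac{\operatorname{cov}_n(X_1,X_2)-\Sigma_{12}}{\operatorname{var}_n(X_2)-\Sigma_{22}}+o_P(n^{-1/2}),
$$
where the subscript $n$ denotes sample moments. The usual errors-in-variables standard errors therefore apply to it.

Assumption 2.1(3) cannot simply be dropped.

**Proposition 2.4.** *Suppose $\Sigma_i$ is constant and $G_0$ satisfies Assumption 2.1(2). If $G_0$ is supported on the zero set of a nonzero polynomial $p$, then the conclusion of Theorem 2.3 fails for $g=p^2$. This includes every finitely supported $G_0$.*

*Proof.* We have $\tau(\hat G)\ge0=\tau(G_0)$. But $\psi$ is a nonconstant polynomial, so $\sqrt n\,P_n\psi$ has a nondegenerate centered Normal limit. ∎

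### 2.2. From completeness to likelihood equations

The tools in this subsection allow heteroskedasticity. Define
$$
D(z)=P_n\left[\varphi_\Sigma(X-z)/\hat f\,\right].
$$
Differentiating the likelihood from $\hat G$ toward a point mass at $z$ gives $D(z)\le1$ for every $z$. Since $\int D\,d\hat G=1$, we have $D=1$ $\hat G$-almost everywhere. One consequence is that $\tau(\hat G)$ equals the sample average of the empirical Bayes posterior means of $g(\mu_i)$, so our results also cover that average.

Let
$$
v=\frac{\hat f-f_0}{\hat f+f_0}\in(-1,1),\qquad \chi^2=\int v^2(\hat f+f_0)\,d\lambda\ \ge\|v\|^2 .
$$
The next lemma shows that $\hat P$ and $P_n$ agree to second order on every score $Ah$ with $h$ bounded.

**Lemma 2.5.** *We have $\chi^2\le2(P_n-P)v$. Moreover, for bounded $h$ and $b=Ah$,*
$$
|(P_n-\hat P)b|\le 2\,|(P_n-P)(bv)|+2\|h\|_\infty\,(P_n-P)v .
$$

*Proof.* Since $2f_0=(1-v)(\hat f+f_0)$, any function $F$ that is integrable under $P$ and $\hat P$ satisfies
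$$
(\hat P-P)F=2P(Fv)+\int Fv^2(\hat f+f_0)\,d\lambda. \tag{1}
$$
Next, $bf_0=\int\varphi_\Sigma(x-\mu)h(\mu)\,dG_0(\mu)$. Therefore
$$
P_n(bf_0/\hat f)=\int hD\,dG_0=Pb-\int h(1-D)\,dG_0 .
$$
Substitute $f_0/\hat f=1-2v+2v^2/(1+v)$ and apply (1) with $F=b$. This gives
$$
(P_n-\hat P)b=2(P_n-P)(bv)-P_n\frac{2bv^2}{1+v}-\int bv^2(\hat f+f_0)\,d\lambda-\int h(1-D)\,dG_0. \tag{2}
$$

When $h=1$, the left side is zero and the three subtracted terms are nonnegative. They thus sum to $2(P_n-P)v$, and the second of them is $\chi^2$. For general $h$ we have $|b|\le\|h\|_\infty$, so each term is at most $\|h\|_\infty$ times its value at $h=1$ in absolute value. ∎

A general function must be approximated by scores. Fix $C_0$ large enough that $R=C_0(\log n)^{1/\kappa}$ satisfies $R^2\ge\log n$ and $P(|X|>R)\le n^{-4}$ for large $n$. Define
$$
\varepsilon_n=\frac{R^{d+1}}{\sqrt n},\qquad K_n(F)=\inf_{h\text{ bounded}}\big\{\|F-Ah\|+\varepsilon_n\|h\|_\infty\big\}.
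$$
Call a nonrandom sequence $F_n$ *tame* if $|F_n(x,\Sigma)|\le(\log n+|x|)^{k_n}$ for large $n$, for some $k_n=o(\log n/\log\log n)$.

**Proposition 2.6.** *Under Assumption 2.1, every tame sequence satisfies*
$$
(\hat P-P_n)F_n=O_P\big(\varepsilon_nK_n(F_n)\big)+o_P(n^{-1/2}).
$$

We thus need $K_n$ to decay faster than a fixed power of $\log n$. Completeness alone shows that $K_n(F)\to0$ for $F$ in the closure of the scores. The following lemma supplies a rate. Let
$$
m=\left\lfloor\frac{\log n}{2\log\log n}\right\rfloor,\qquad 
\mathcal U_n=\Big\{u:\ \|u\|\le1,\ \int|A^*u|\,dG_0\le\varepsilon_n\Big\}.
$$

**Lemma 2.7 (Quantitative completeness).** *Under Assumption 2.1, the following hold.*

1. *$K_n(F)=\sup_{u\in\mathcal U_n}\langle F,u\rangle$ for every $F\in L^2(P)$.*
2. *$A^*u$ is entire for every $u\in L^2(P)$.*
3. *For large $n$, every $u\in\mathcal U_n$ satisfies $|\partial^\alpha A^*u(\mu)|\le\alpha!\,2^{-m}$ for all multi-indices $\alpha$ and all real $\mu$ with $|\mu|\le m^{1/4}-1$.*

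## 3. Heteroskedastic measurements

When $\Sigma_i$ varies, observations of every precision share one prior. This creates overidentifying restrictions in the sense of Chen and Santos (2018), and many functions $\psi$ solve $A^*\psi=g$.

Let $\mathcal T$ be the closure of $\{Ah:h\text{ bounded}\}$ in $L^2(P)$, and let $\tilde\psi$ be the projection of $\psi$ onto $\mathcal T$. It does not depend on which solution $\psi$ is chosen.

The function $\tilde\psi-\tau(G_0)$ is the efficient influence function. Indeed, for bounded $h$ with $\int h\,dG_0=0$, the path $(1+th)\,dG_0$ has score $Ah$, and $\tau$ has derivative $\int gh\,dG_0=\langle\tilde\psi,Ah\rangle$ along it. Scores for $Q$ are orthogonal to these scores and leave $\tau$ unchanged.

**Theorem 3.1.** *Suppose Assumption 2.1 holds and $G_0$ has compact support. If $g$ is estimable of order $\infty$, then*
$$
\tau(\hat G)-\tau(G_0)=(P_n-P)\tilde\psi+o_P(n^{-1/2}).
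$$
*Hence $\tau(\hat G)$ is regular, asymptotically Normal and semiparametrically efficient.*

The estimator does not use knowledge of the support of $G_0$. Since $\operatorname{var}_P\tilde\psi\le\operatorname{var}_P\psi$, an interval centered at $\tau(\hat G)$ with the classical standard error is asymptotically valid, though possibly conservative.

The inequality can be strict. Take $d=1$ and $g(\mu)=\mu$, and write $\sigma_\mu^2$ for the variance of $G_0$. One solution of $A^*\psi=g$ is
$$
\psi=\tau(G_0)+w(\Sigma)\,(x-\tau(G_0)),\qquad w(\Sigma)\propto(\sigma_\mu^2+\Sigma)^{-1},\qquad E\,w(\Sigma)=1.
$$
So the asymptotic variance of the NPMLE mean is at most $1/E[(\sigma_\mu^2+\Sigma)^{-1}]$. Unless $\Sigma$ is constant, Jensen's inequality puts this strictly below $\sigma_\mu^2+E\Sigma$, the asymptotic variance of the sample mean.

The difficulty in Theorem 3.1 is that $\tilde\psi$ is defined by a projection, so its smoothness is not given. We use an Ornstein–Uhlenbeck operator that acts on functions of $\mu$ in the same way for every $\Sigma$, and that is self-adjoint in $L^2(P)$ up to lower-order terms. An elliptic regularity argument then transfers smoothness from $\psi$ to finite-dimensional approximations of $\tilde\psi$.

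## 4. Conclusion

Moments and other smooth features of the Gaussian NPMLE are asymptotically Normal and efficient. When the model is just identified, the NPMLE reproduces the classical correction. Under heteroskedasticity and precision independence, it also exploits the additional restrictions without any estimated weights.

Our results are pointwise in $G_0$ and leave three cases open. These are rough influence functions such as indicators, singular priors not covered by Proposition 2.4, and heteroskedastic noise combined with a prior of unbounded support.

## Appendix A. Proof of Proposition 2.6

Throughout the appendices, $n$ is large, and $c$ and $C$ are positive constants that may change between occurrences. They never depend on $n$ or $\Sigma$. Since $G_0$ gives mass at least $1/2$ to some ball,
$$
f_0(x,\Sigma)\ge c\,\varphi_\Sigma(x)\,e^{-C|x|}. \tag{3}
$$

Let $\mathcal E$ be the event $\max_i|X_i|\le R$, whose probability tends to one. The measure $\hat G$ is concentrated on the maximizers of $D$. At such a point $z$, the equation $\nabla D(z)=0$ reads $\sum_iw_i\Sigma_i^{-1}(X_i-z)=0$ for some positive weights $w_i$. Hence $|z|\le C_1\max_i|X_i|$ for a constant $C_1$.

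On $\mathcal E$, therefore, $\hat G$ belongs to the set $\mathcal G_n$ of distributions on $\{|\mu|\le C_1R\}$. For $G\in\mathcal G_n$, write $v_G=(f_G-f_0)/(f_G+f_0)$.

**Lemma A.1.** *Let $b_n$ be nonrandom functions with $|b_n|\le1$. With probability tending to one,*
$$
|(P_n-P)(b_nv_G)|\le C(\varepsilon_n\|v_G\|+\varepsilon_n^2)\qquad\text{for all }G\in\mathcal G_n .
$$

*Proof.* We first build a finite net. For $|x|\le R$ and $|\mu|\le C_1R$, the exponent $q=(x-\mu)'\Sigma^{-1}(x-\mu)/2$ lies in $[0,CR^2]$. As a polynomial in $\mu/(C_1R)$, its absolute coefficients sum to at most $CR^2$.

Let $J=\lceil C'R^2\rceil$ with $C'$ large. The order-$J$ Taylor polynomial of $e^{-q}$ in $q$ has error at most $e^{-J}$. As a polynomial in $\mu/(C_1R)$, it has degree at most $2J$, and its absolute coefficients sum to at most $e^{CR^2}$, with $C$ independent of $C'$.

Suppose the moments of $\mu/(C_1R)$ under $G$ and $G'$ agree within $e^{-J}$ up to degree $2J$. Then $|f_G-f_{G'}|\le Ce^{CR^2-J}$ on $\{|x|\le R\}$. On that set, (3) gives $f_0\ge e^{-CR^2}$. Also $|v_G-v_{G'}|\le2|f_G-f_{G'}|/f_0$ and $n\le e^{R^2}$. So for $C'$ large,
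$$
|v_G-v_{G'}|\le1/n\qquad\text{on }\{|x|\le R\}.
$$

There are $O(R^{2d})$ such moments, each in $[-1,1]$. Partition their range into cubes of side $e^{-J}$, and choose one member of $\mathcal G_n$ from each occupied cube. This gives a net $G_1,\dots,G_M$ with $\log M\le CR^{2d+2}=Cn\varepsilon_n^2$.

Bernstein's inequality and a union bound give the claim for $G_1,\dots,G_M$ with probability at least $1-2/n$. On $\mathcal E$, replacing $G$ by its net point changes both $(P_n-P)(b_nv_G)$ and $\|v_G\|$ by $O(1/n)$, because $P(|X|>R)\le n^{-4}$. ∎

*Proof of Proposition 2.6.* Apply Lemma A.1 with $b_n=1$. By Lemma 2.5, $\chi^2\le C(\varepsilon_n\chi+\varepsilon_n^2)$ with probability tending to one. Thus $\chi=O_P(\varepsilon_n)$ and $(P_n-P)v=O_P(\varepsilon_n^2)$.

Choose a nonrandom $h_n$ that comes within $1/n$ of the infimum defining $K_n(F_n)$. Lemma 2.5, together with Lemma A.1 for $b_n=Ah_n/\|h_n\|_\infty$, gives
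$$
(\hat P-P_n)Ah_n=O_P(\varepsilon_n^2\|h_n\|_\infty).
$$
(This is trivial if $h_n=0$.)

Let $r_n=F_n-Ah_n$. Chebyshev's inequality gives $(P_n-P)r_n=O_P(\|r_n\|/\sqrt n)$. By (1),
$$
|(\hat P-P)r_n|\le2\|r_n\|\chi+\|h_n\|_\infty\chi^2+\int|F_n|v^2(\hat f+f_0)\,d\lambda .
$$

It remains to bound the last integral. On $\mathcal E$, the set $\{|x|>CR\}$ has probability at most $n^{-4}$ under both $P$ and $\hat P$, for $C$ large. Off this set, tameness gives $|F_n|\le n^{o(1)}$. Moments of $|X|$ of order $j\ge1$ are at most $(Cj)^{j/\kappa}$ under $P$ and at most $(CR+C\sqrt j)^j$ under $\hat P$. Hence $(P+\hat P)F_n^2\le n^{o(1)}$.

By Cauchy–Schwarz, the integral is at most $n^{o(1)}\chi^2+n^{-2+o(1)}$, which is $o_P(n^{-1/2})$. The result follows from
$$
(\hat P-P_n)F_n=(\hat P-P_n)Ah_n+(\hat P-P)r_n-(P_n-P)r_n .\qquad∎
$$

## Appendix B. Proof of Lemma 2.7

*Part (1).* We have
$$
K_n(F)=\inf_h\ \sup_{\|u\|\le1}\Big\{\langle F,u\rangle-\int h\,A^*u\,dG_0+\varepsilon_n\|h\|_\infty\Big\}.
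$$
The expression in braces is convex in $h$. It is affine and weakly continuous in $u$, and the unit ball is weakly compact. The minimax theorem of Fan (1953) therefore lets us exchange the infimum and the supremum. The infimum over $h$ equals $\langle F,u\rangle$ if $u\in\mathcal U_n$, and $-\infty$ otherwise.

*Part (2).* Let $\|u\|\le1$ and $W=A^*u$. For $z\in\mathbb C^d$ we have $|\varphi_\Sigma(x-z)|\le\varphi_\Sigma(x)e^{C|x||z|+C|z|^2}$. By Cauchy–Schwarz and (3),
$$
|W(z)|^2\le\int|\varphi_\Sigma(x-z)|^2/f_0\,d\lambda\le Ce^{C|z|^2}.
$$
The same bound justifies differentiating under the integral, so $W$ is entire.

*Part (3).* Write $W(z)=\sum_\alpha W_\alpha z^\alpha$. For $|\alpha|=j\ge1$, Cauchy's estimate on the polydisc of radius $\sqrt j$ gives
$$
|W_\alpha|\le C^{j}j^{-j/2}. \tag{4}
$$
By Assumption 2.1(3), there are a cube $B$ and a set $S\subset B$ of positive volume on which $G_0\ge c\cdot\text{Lebesgue}$. Let $p$ be the degree-$m$ Taylor polynomial of $W$. By (4), $|W-p|\le C^mm^{-m/2}$ on $B$.

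Since $\varepsilon_n\le n^{-1/4}\le m^{-m/2}$ and $u\in\mathcal U_n$, we obtain $\int_S|p|\le C^mm^{-m/2}$. By Markov's inequality, $|p|\le C^mm^{-m/2}$ on a subset $S'\subset S$ with at least half the volume of $S$.

The Remez inequality of Brudnyi and Ganzburg (1973) states that, for any polynomial $p$ of degree at most $m$ and any measurable subset $S'$ of a convex body $B$,
$$
\sup_B|p|\le\big(4d\operatorname{vol}(B)/\operatorname{vol}(S')\big)^m\sup_{S'}|p| .
$$
The coefficients of $p$ are at most $C^m\sup_B|p|$, as one sees by expanding $p$ in products of Chebyshev polynomials. Hence $|W_\alpha|\le C^mm^{-m/2}$ for $|\alpha|\le m$.

Combine this with (4) for $|\alpha|>m$. On the polydisc of radius $m^{1/4}$, we get $|W|\le C^mm^{-m/4}\le2^{-m}$. Cauchy's estimate on the unit polydisc around $\mu$ finishes the proof. ∎

## Appendix C. Proof of Theorem 2.3

A linear change of variables reduces the problem to $\Sigma=I$, and we may take $s$ finite. Let $\gamma$ be the standard Gaussian measure and $H_\alpha$ its orthonormal Hermite polynomials. Choose $\delta\in(0,1)$ with $(1-\delta)s>2(d+1)/\kappa$, and set $k=\lfloor(\log n)^{1-\delta}\rfloor$.

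Fix $u\in\mathcal U_n$ and write $X=\mu+Z$. Let $\psi_\alpha(\mu)$ and $u_\alpha(\mu)$ be the Hermite coefficients of $\psi(\mu+\cdot)$ and $u(\mu+\cdot)$. Then
$$
\langle\psi,u\rangle=E\sum_\alpha\psi_\alpha(\mu)u_\alpha(\mu),\qquad E\sum_\alpha u_\alpha(\mu)^2\le1,\qquad u_\alpha=\frac{\partial^\alpha A^*u}{\sqrt{\alpha!}} .
$$
We split the sum into three parts and apply Cauchy–Schwarz to each.

- *Large $\mu$.* The event $|\mu|>m^{1/4}-1$ contributes at most $C\,G_0(|\mu|>m^{1/4}-1)^{1/4}\le C\exp(-cm^{\kappa/4})$.
- *High degrees.* Gaussian integration by parts gives
$$E\sum_\alpha|\alpha|(|\alpha|-1)\cdots(|\alpha|-s+1)\,\psi_\alpha(\mu)^2=E|\nabla^s\psi(X)|^2<\infty .$$
So the terms with $|\alpha|>k$ contribute at most $Ck^{-s/2}$.
- *The remaining terms.* By Lemma 2.7(3), these contribute at most $C(k+1)^d\,k!\,2^{-m}$. This is at most $2^{-m/2}$, since $k\log k=o(m)$.

By Lemma 2.7(1), $K_n(\psi)\le Ck^{-s/2}$. The choice of $\delta$ then gives $\sqrt n\,\varepsilon_nK_n(\psi)\to0$. The function $\psi$ is tame and $\hat P\psi=\tau(\hat G)$, so Proposition 2.6 yields the expansion.

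For efficiency, suppose $u$ is orthogonal to every score $Ah$. Then the entire function $A^*u$ vanishes on a set of positive volume, and hence everywhere. Completeness of the Gaussian family gives $u=0$. The tangent space thus contains all mean-zero functions, and $\psi-P\psi$ is the efficient influence function. An estimator that is asymptotically linear with this influence function is regular and efficient (van der Vaart, 2000, Lemma 25.23). ∎

## Appendix D. Proof of Theorem 3.1

**Remark.** We approximate $\tilde\psi$ by a finite-dimensional projection $\psi_k$. Lemma D.1 shows that $\psi_k$ is smooth, uniformly in $k$. Lemma D.2 then lets us modify $\psi_k$ slightly so that it becomes exactly unbiased for $g$. Proposition 2.6 applies to the modified function.

We can take $\kappa=2$. Set $r=2d+3$ and $k=\lfloor\sqrt{\log n}\rfloor$. For each $\Sigma$, use the coordinate $y=\Sigma^{-1/2}x$. The conditional law of $y$ given $\Sigma$ is $e^V\,d\gamma$, where
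$$
V(y)=\log\int\exp\big(y'\Sigma^{-1/2}\mu-\tfrac12\mu'\Sigma^{-1}\mu\big)\,dG_0(\mu).
$$
The derivatives of $V$ are cumulants of a law on a fixed bounded set. So each derivative of positive order is bounded uniformly in $(y,\Sigma)$, and $|V(y)|\le C(1+|y|)$.

Let $\mathcal S$ be the class of functions that are smooth in $y$ and whose derivatives of each order, including order zero, grow at most exponentially, uniformly in $\Sigma$. Integration by parts against $\gamma$ is valid on $\mathcal S$. We use four operators, each acting in $y$ for fixed $\Sigma$.

- $\Pi_j$ is the $L^2(\gamma)$ projection onto the span of $\{H_\alpha:|\alpha|=j\}$.
- $L=-\Delta+y\cdot\nabla$ is the Ornstein–Uhlenbeck operator, with $L\Pi_j=j\Pi_j$.
- $L^*=e^{-V}Le^{V}$ is the formal adjoint of $L$ in $L^2(P)$.
- $S_t=e^{-tL}$ is the semigroup generated by $L$. It preserves $\mathcal S$, by Mehler's formula.

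**Lemma D.1.** *For $F\in\mathcal S$, we have $\|L^rF-L^{*r}F\|\le\frac12\|L^{*r}F\|+C\|F\|$.*

*Proof.* Fix $\Sigma$. The map $F\mapsto q=e^{V/2}F$ is an isometry from $L^2(e^V\gamma)$ to $L^2(\gamma)$. It carries $L$ to $L+B_+$ and $L^*$ to $L+B_-$, where
$$
B_\pm=\pm\big(\nabla V\cdot\nabla-\tfrac12y\cdot\nabla V+\tfrac12\Delta V\big)-\tfrac14|\nabla V|^2 .
$$

Say that an operator has order $j$ if it is a finite sum of terms $a(y)y^\alpha\partial^\beta$ with $|\alpha|+|\beta|\le j$, where $a$ and all its derivatives are bounded. Orders add under composition. The operator $L$ has order 2, and $B_\pm$ has order 1. Hence $(L+B_\pm)^r=L^r+B_{r,\pm}$, where $B_{r,\pm}$ has order $2r-1$.

The operators $\partial_i$ and $y_i-\partial_i$ lower and raise the Hermite degree by one. At degree $j$, their norms are at most $\sqrt{j+1}$. It follows that
$$
\|B_{r,\pm}q\|_\gamma\le C\|(1+L)^{r-1/2}q\|_\gamma\le\tfrac16\|L^rq\|_\gamma+C\|q\|_\gamma .
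$$
In particular, $\|L^rq\|_\gamma\le\frac65\|(L+B_-)^rq\|_\gamma+C\|q\|_\gamma$. Therefore
$$
\|(B_{r,+}-B_{r,-})q\|_\gamma\le\tfrac25\|(L+B_-)^rq\|_\gamma+C\|q\|_\gamma .
$$
The constants are uniform in $\Sigma$, so taking $L^2(Q)$ norms proves the lemma. ∎

The next lemma adapts a standard construction from approximation theory to the weighted norm.

**Lemma D.2.** *There are weights $w_j\in[0,1]$, depending on $k$ but not on $\Sigma$, such that $T_k=\sum_{j\le k}w_j\Pi_j$ satisfies*
$$
\|F-T_kF\|\le Ck^{-r/2}\big(\|L^rF\|+\|F\|\big)\qquad\text{for all }F\in\mathcal S .
$$

*Proof.* We need bounds on $S_t$ and on $\Pi_j$. Integration by parts gives
$$
\int(LF)F\,e^Vd\gamma=\int\big(|\nabla F|^2+F\,\nabla F\cdot\nabla V\big)e^Vd\gamma\ge-C\int F^2e^Vd\gamma .
$$
By Grönwall's inequality, $\|S_tF\|\le e^{Ct}\|F\|$.

In one dimension, the translation formula for Hermite polynomials gives
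$$
\int H_j^2e^{ay}\,d\gamma=e^{a^2/2}\sum_{l=0}^j\binom jl\frac{a^{2l}}{l!}\le e^{a^2/2+2|a|\sqrt j}.
$$
Since $e^{|V|}$ is bounded by a fixed finite sum of exponentials $Ce^{a'y}$, it follows that $\int H_\alpha^2e^{\pm V}d\gamma\le Ce^{C\sqrt{|\alpha|}}$. Cauchy–Schwarz then gives $\|\Pi_jF\|\le Ce^{C_2\sqrt j}\|F\|$ for a constant $C_2$.

Set $t=(C_2+1)/\sqrt k$ and $w_j=1-(1-e^{-tj})^r$, so that $w_j\le re^{-tj}$. Then
$$
F-T_kF=(I-S_t)^rF+\sum_{j>k}w_j\Pi_jF .
$$
The first term equals $\int_{[0,t]^r}S_{t_1+\dots+t_r}L^rF\,dt_1\cdots dt_r$, so its norm is at most $Ct^r\|L^rF\|$. For $j>k$ we have $tj\ge(C_2+1)\sqrt j$. So the second term has norm at most $C\sum_{j>k}e^{-\sqrt j}\|F\|\le Ck^{-r/2}\|F\|$. ∎

*Proof of Theorem 3.1.*

**Step 1: the projection.** Define
$$
e_\alpha(x,\Sigma)=\frac{\partial_z^\alpha\varphi_\Sigma(x-z)|_{z=0}}{f_0(x,\Sigma)},\qquad\mathcal H_k=\operatorname{span}\{e_\alpha:|\alpha|\le k\}\subset\mathcal S .
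$$
Then $\langle u,e_\alpha\rangle=\partial^\alpha A^*u(0)$ for every $u\in L^2(P)$.

A function $u$ is orthogonal to $\mathcal T$ if and only if $A^*u=0$ $G_0$-almost everywhere. By Lemma 2.7(2) and Assumption 2.1(3), this holds if and only if $A^*u\equiv0$, that is, if and only if $u$ is orthogonal to every $e_\alpha$. So $\bigcup_k\mathcal H_k$ is a dense subspace of $\mathcal T$. The projection $\psi_k$ of $\psi$ onto $\mathcal H_k$ therefore converges to $\tilde\psi$ in $L^2(P)$.

**Step 2: uniform smoothness.** The function $e^Ve_\alpha$ is a combination of Hermite polynomials of degree exactly $|\alpha|$. Hence $L^*e_\alpha=|\alpha|e_\alpha$, and $L^*$ preserves $\mathcal H_k$.

Let $\nu=L^{*r}\psi_k$. Since $L^{*r}\nu\in\mathcal H_k$,
$$
\langle L^r\psi_k,\nu\rangle=\langle\psi_k,L^{*r}\nu\rangle=\langle\psi,L^{*r}\nu\rangle=\langle L^r\psi,\nu\rangle .
$$
By Lemma D.1 and $\|\psi_k\|\le\|\psi\|$,
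$$
\|\nu\|^2\le\|L^r\psi\|\,\|\nu\|+\big(\tfrac12\|\nu\|+C\|\psi\|\big)\|\nu\| .
$$
Thus $\|\nu\|\le C$. A second use of Lemma D.1 gives $\|L^r\psi_k\|\le C$, uniformly in $k$.

**Step 3: restoring unbiasedness.** Define $F_n=\psi-T_k(\psi-\psi_k)$.

The Hermite generating function shows that, for $F\in\mathcal S$, the function $A^*\Pi_jF$ is the degree-$j$ homogeneous part of the Taylor series of $A^*F$. For $F=\psi-\psi_k$, these parts vanish for $j\le k$, because $F\perp\mathcal H_k$. Hence $A^*F_n=A^*\psi=g$, and so
$$
\hat PF_n=\tau(\hat G),\qquad PF_n=\tau(G_0).
$$
Moreover, $F_n-\psi_k=(I-T_k)(\psi-\psi_k)$. Lemma D.2 and Step 2 give
$$
\|F_n-\psi_k\|\le Ck^{-r/2}. \tag{5}
$$

**Step 4: checking the conditions of Proposition 2.6.** Write $\psi_k=\sum_{|\alpha|\le k}a_\alpha e_\alpha$. Let $M_\alpha(x,\Sigma)=E(x+iZ)^\alpha$ with $Z\sim N(0,\Sigma)$. Then $A^*M_\alpha(z)=z^\alpha$ and $\|M_\alpha\|\le(Ck)^k$. Consequently,
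$$
|a_\alpha|=|\langle\psi_k,M_\alpha\rangle|/\alpha!\le e^{Ck\log k}.
$$

Both $|H_\alpha(y)|$ and $|e^Ve_\alpha|$ are at most $(C\sqrt k+C|y|)^k$ for $|\alpha|\le k$. So $\|\psi-\psi_k\|_{L^2(\gamma)}\le e^{Ck\log k}$ for every $\Sigma$, and
$$
|T_k(\psi-\psi_k)|\le e^{Ck\log k}(1+|x|)^k .
$$
Thus $F_n$ is tame.

By Lemma 2.7 and $k\log k=o(m)$,
$$
K_n(\psi_k)=\sup_{u\in\mathcal U_n}\sum_{|\alpha|\le k}a_\alpha\,\partial^\alpha A^*u(0)\le e^{Ck\log k}\,2^{-m}\le2^{-m/2}.
$$
Together with (5), this gives $K_n(F_n)\le Ck^{-r/2}$. Hence
$$
\sqrt n\,\varepsilon_nK_n(F_n)\le C(\log n)^{(d+1)/2-r/4}\to0 .
$$

**Step 5: conclusion.** Proposition 2.6 and Step 3 give
$$
\tau(\hat G)-\tau(G_0)=(P_n-P)F_n+o_P(n^{-1/2}).
$$
By (5) and Step 1, $\|F_n-\tilde\psi\|\to0$. Chebyshev's inequality therefore lets us replace $F_n$ by $\tilde\psi$. Regularity and efficiency follow from Lemma 25.23 of van der Vaart (2000). ∎
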